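\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb,amsmath,lmodern,enumitem,hyperref}
\setlist[enumerate]{label=\upshape(\arabic*)}

\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\def\<{\langle}
\def\>{\rangle}
\def\F{\mathbb F}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\O{\mathcal O}
\def\Ac{\mathcal A}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sel}{Sel}

\begin{document}

\title{Rational points on diagonal cubic surfaces}
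\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colliot-Th\'el\`ene, Kanevsky and Sansuc conjectured that a diagonal cubic surface over $\Q$ has a rational point whenever its Brauer--Manin set is non-empty. Swinnerton-Dyer deduced this from the finiteness of Tate--Shafarevich groups when the coefficients satisfy certain local conditions. We deduce it for all diagonal cubic surfaces, over every number field that does not contain a primitive cube root of unity. We also treat common values of any number of diagonal binary cubic forms with independent coefficients.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a number field, and let $V\subset\mathbb P^3_K$ be the surface
\[ax^3+by^3+cz^3+dw^3=0,\qquad a,b,c,d\in K^\times.\]
Selmer \cite{selmer} showed that $V$ satisfies the Hasse principle when $ab/cd$ is a cube. Cassels and Guy \cite{cg} showed that the principle fails over $\Q$ for the coefficients $5,9,10,12$. Colliot-Th\'el\`ene, Kanevsky and Sansuc \cite{ctks} computed the Brauer--Manin obstruction for these surfaces. On the basis of extensive calculations, they conjectured that it accounts for every failure of the Hasse principle over $\Q$.

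To find a point on $V$, one can look for $B\in K^\times$ such that both genus one curves $ax^3+by^3=B$ and $cz^3+dw^3=B$ have rational points. Heath-Brown \cite{hb} treated certain coefficients, assuming a parity conjecture. Swinnerton-Dyer \cite{sd} worked over any $K$ not containing a primitive cube root of unity $\omega$, and assumed the finiteness of Tate--Shafarevich groups. He proved the Hasse principle under conditions on the primes dividing the coefficients. For instance, it suffices that there be two primes not above $3$, one dividing only $a$ and the other only $c$, with exponents prime to $3$. His conditions force the Brauer--Manin obstruction to vanish, and they allow a first descent to succeed. In general a first descent leaves Selmer classes that no choice of $B$ removes.

\subsection{Setting and results} The following statement is the source of all rational points in this paper.
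\begin{quote}
$(\Sha)$\quad For every number field $F$ and every $A\in F^\times$, the Tate--Shafarevich group of the elliptic curve $X^3+Y^3=AZ^3$ over $F$ has finite $3$-primary part.
\end{quote}
The finiteness of Tate--Shafarevich groups over number fields is a recent theorem of OpenAI, which we quote from the account in \cite[\S1]{gehrunger}. Granting that theorem, our results are unconditional. Since it is so recent, we keep $(\Sha)$ visible as a hypothesis. It is used only in Lemma~\ref{lem:rank}.

\begin{thm}[{proved in Section~\ref{sect:proof}}]\label{thm:main}
Assume $(\Sha)$. Let $K$ be a number field with $\omega\notin K$, and let $V/K$ be a diagonal cubic surface. If $V(\mathbb A_K)^{\Br}\neq\emptyset$, then $V(K)\neq\emptyset$. In particular, the conjecture of Colliot-Th\'el\`ene, Kanevsky and Sansuc holds.
\end{thm}

Part of the argument applies to any number of curves. Given $r\geq2$ and $a_i,a_i'\in K^\times$, let $\mathcal Z$ be the smooth affine variety
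\begin{equation}\label{eq:Z}
a_1x_1^3+a_1'y_1^3=\dots=a_rx_r^3+a_r'y_r^3\neq0,
\end{equation}
and put $m_i=a_i'/a_i$ and $c_i=a_ia_i'$. The quotient of $\mathcal Z$ by scaling is birational to the quotient of a product of $r$ genus one curves by $\mu_3$. It is an analogue of a Kummer variety, and has Kodaira dimension $0$ when $r\geq3$.

\begin{thm}[{proved in Section~\ref{sect:second}}]\label{thm:systems}
Assume $(\Sha)$ and $\omega\notin K$. Suppose that $m_1,\dots,m_r,c_2/c_1,\dots,c_r/c_1$ are independent modulo cubes, and that some point of $\prod_v\mathcal Z(K_v)$ is orthogonal to the unramified Brauer group $\Br_{\mathrm{nr}}\mathcal Z$.
\begin{enumerate}
\item If $\omega\in K_v$ for every finite place $v$ at which $3$ or some coefficient is not a unit, then $\mathcal Z(K)\neq\emptyset$.
\item In all cases, $\mathcal Z$ has a point over a quadratic extension of $K$, and a zero-cycle of degree one over $K$.
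\end{enumerate}
\end{thm}

\begin{rem}
We prove nothing about weak approximation. The method also says nothing when $\omega\in K$, because the elliptic curves involved then have even rank.

The general strategy is Swinnerton-Dyer's. For Kummer varieties, Harpaz \cite{harpaz} added a second descent to it. Our formula for the variation of the Cassels--Tate pairing is a cubic version of formulas of Smith \cite{smith_gov} and Morgan \cite{morgan}. Koymans and Smith \cite{ks} have studied this pairing statistically for the same elliptic curves. In Section~\ref{sect:third} we control a higher pairing through its differences over a grid of twists, an idea due to Smith \cite{smith}.
\end{rem}

\subsection{Structure of the paper} Section~\ref{sect:twist} describes how a Cassels--Tate pairing changes under a cubic twist, and Section~\ref{sect:curves} applies this to the curves $X^3+Y^3=AZ^3$. In Section~\ref{sect:brauer} we turn the Brauer--Manin condition into a relation between pairings. Section~\ref{sect:second} shows that this relation is the only constraint when the Selmer groups of the curves are sufficiently different. If the product of three coefficients of $V$ is a cube, the Selmer groups can coincide for every $B$, and Section~\ref{sect:third} treats this case by a third descent. Section~\ref{sect:proof} concludes the proof.

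\section*{Notation and conventions}

Throughout, $K$ is a number field with $\omega\notin K$. A finite set of places $\Sigma$ always contains the infinite places and the places above $3$.

\medskip
\begin{center}
\begin{tabular}{cp{0.74\textwidth}}
$k$, $\epsilon$ & the field $K(\omega)$ and its quadratic character;\\
$G_K$, $G_v$ & the absolute Galois group and a decomposition group;\\
$\O$, $\pi$ & the ring $\Z[\omega]$ and its element $\omega-\omega^2$;\\
$\mu$ & the module $\mu_3$, identified with $\F_3(\epsilon)$ by means of $\omega$;\\
$K^\times/3$ & the group $K^\times/K^{\times3}=H^1(K,\mu)$;\\
$\kappa_x$ & the cocycle given by a chosen cube root of $x$;\\
$K(\Sigma)$ & the classes $x\in K^\times/3$ with $3\mid v(x)$ for all $v\notin\Sigma$;\\
$\Gamma_\Sigma$ & the Galois group of the maximal abelian extension of $K$ of exponent $3$ that is unramified outside $\Sigma$;\\
$\inv_v$ & the local invariant on $H^2(K_v,\mu)$, scaled to have values in $\F_3$.
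\end{tabular}
\end{center}
\medskip

A place $v$ is \emph{split} if $\omega\in K_v$. It is \emph{inert} if it is finite, not above $3$, and not split. Every unit at an inert place is a cube.

We use three standard facts. First, $H^3(K,\mu)=0$, and a class in $H^2(K,\mu)$ or $H^2(K,\F_3)$ that vanishes everywhere locally is zero.

Second, $K^\times/3$ and $H^1(K,\F_3)$ are the two eigenspaces of $\Hom(G_k,\F_3)$. Their values on an element $g\in G_k$ can therefore be prescribed independently. We write $x(g)$ for $\kappa_x(g)$ when $g\in G_k$.

Third, let $B_v\in K_v^\times$ be given for $v\in\Sigma$, and let integers $n_v$, almost all zero, be given for $v\notin\Sigma$. By class field theory, there is $B\in K^\times$ with $B\in B_vK_v^{\times3}$ on $\Sigma$ and $v(B)\equiv n_v\bmod 3$ off $\Sigma$ if and only if
\begin{equation}\tag{CF}\label{eq:cf}
\sum_{v\in\Sigma}\rec_v(B_v)+\sum_{v\notin\Sigma}n_v\Frob_v=0\quad\text{in }\Gamma_\Sigma.
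\end{equation}

\section{Cassels--Tate pairings and cubic twists}\label{sect:twist}

\subsection{Local conditions} Let $N$ be a finite $G_K$-module of $3$-power order. \emph{Local conditions} on $N$ are subgroups of the groups $H^1(K_v,N)$, equal to the unramified subgroup for almost all $v$. They define a Selmer group $\Sel(N)\subset H^1(K,N)$. We give a submodule the inverse image conditions, a quotient the image conditions, and the Cartier dual $N^\vee$ the orthogonal conditions.

\subsection{The pairing}\label{subs:pairing} Let $0\to N_1\to N\to N_2\to0$ be exact, with $3N_1=0$. Let $\xi$ and $\eta$ be cocycles representing classes in $\Sel(N_2)$ and $\Sel(N_1^\vee)$. Lift $\xi$ to a cochain $\tilde\xi$ with values in $N$, and choose a $2$-cochain $e$ with values in $\mu$ such that $de=d\tilde\xi\cup\eta$. For each $v$, lift $\xi|_{G_v}$ to a cocycle $\xi_v$ that satisfies the local condition on $N$. Put
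\begin{equation}\label{eq:ct}
\<\xi,\eta\>_N=\sum_v\inv_v\bigl((\tilde\xi-\xi_v)\cup\eta-e\bigr).
\end{equation}
This is a bilinear pairing, independent of all choices. Its left kernel is the image of $\Sel(N)$, and its right kernel is the image of $\Sel(N^\vee)$; see Morgan--Smith \cite{ms}. When $\tilde\xi$ is a cocycle we take $e=0$.

\subsection{Twist families}\label{subs:family} Let $\Pi$ be the Galois group over $K$ of the maximal pro-$3$ extension of $k$. Then $\Pi=\Pi_0\rtimes\<\tau\>$, where $\Pi_0$ is pro-$3$ and $\tau$ has order $2$.

Let $P$ be a finite $\O/\pi^2$-module with a semilinear action of $\Pi$. For $b\in K^\times$, let $P^b$ be the group $P$ with $g$ acting as $\omega^{\kappa_b(g)}g$. Twisting does not change the Galois modules $\pi P$ and $P/\pi P$. We call $P$ a \emph{twist family} if all the $P^b$ are equipped with local conditions such that:
\begin{enumerate}
\item at split places the conditions are $\O$-submodules;
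\item the conditions on $P$ and $P^b$ agree at $v$ if $\kappa_b$ vanishes on $G_v$;
\item outside a fixed finite set of places, the condition on $P^b$ is the unramified one whenever $3\mid v(b)$.
\end{enumerate}
The formula $\{z,f\}=f((\omega-1)z)$ defines a Galois-invariant pairing
\[P/\pi P\times(\pi P)^\vee\to\F_3.\]
Indeed, $G_K$ acts through $\epsilon$ both on $\mu$ and on $\pi\O/\pi^2\O$.

\subsection{Tests}\label{subs:tests} Fix a homomorphism $\lambda:K^\times/3\to\F_3$. Choose $g_0\in\Pi_0$ with $x(g_0)=-\lambda(x)$ for all $x$, and put $g_\lambda=g_0\tau g_0^{-1}\tau$. Then $x(g_\lambda)=\lambda(x)$ for all $x$.

Let $H$ be the closed subgroup generated by $g_\lambda$ and $\tau$. It is generated by two involutions, so $H^1(H,\F_3)=0$. Evaluation at $g_\lambda$ embeds $H^1(H,\mu)$ in $\F_3$.

A \emph{test} is a triple $(P,\xi,\eta)$, where $P$ is a twist family, and $\xi\in\Sel(P/\pi P)$ and $\eta\in\Sel((\pi P)^\vee)$ restrict to zero on $H$. The cocycles factor through $\Pi$, and we always choose them to vanish on $H$.

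\begin{lem}\label{lem:omega}
For every test there is a cochain $\Omega:\Pi\to\F_3$ such that
\begin{equation}\label{eq:omega}
\Omega(gg')=\Omega(g)+\Omega(g')-\{\xi(g),g\eta(g')\}.
\end{equation}
It vanishes on $H$.
\end{lem}

\begin{proof}
We must show that $\xi\cup\eta\in H^2(K,\F_3)$ is locally trivial. If $v$ is not split, then $H^2(K_v,\F_3)=0$. If $v$ is split, then $(\omega-1)\xi$ satisfies the local condition on $\pi P$ by \ref{subs:family}.(1), so it is orthogonal to $\eta$.

Thus $\Omega$ exists on $G_K$. It is a homomorphism on any subgroup on which $\xi$ vanishes. Neither $\ker(G_K\to\Pi)$ nor $H$ has a quotient of order $3$. Hence $\Omega$ factors through $\Pi$ and vanishes on $H$.
\end{proof}

\begin{prop}\label{prop:variation}
Suppose given finitely many tests, a finite set of places $\Sigma$, and $h\in[\Pi_0,\Pi_0]$ with $\xi(h)=0$ and $\eta(h)=0$ for every test. Then there are $b\in K^\times$ and a split place $p\notin\Sigma$ with the following properties.
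\begin{enumerate}
\item The element $b$ is a cube at every place of $\Sigma$. Its valuation is $1$ modulo $3$ at $p$, and $0$ modulo $3$ elsewhere.
\item A class $x\in K(\Sigma)$ is a cube at $p$ if and only if $\lambda(x)=0$.
\item For every test, $\xi$ and $\eta$ satisfy the local conditions induced by $P^b$, and
\[\<\xi,\eta\>_{P^b}=\<\xi,\eta\>_P\pm\Omega(h).\]
The sign is the same for all tests.
\end{enumerate}
\end{prop}

\begin{proof}
For each test choose $\tilde\xi$ and $e$ as in \ref{subs:pairing}, with $\tilde\xi(g)=0$ whenever $\xi(g)=0$. Enlarge $\Sigma$ so that it contains the exceptional places of \ref{subs:family}.(3), and so that all modules and cochains are unramified outside $\Sigma$.

Take a finite quotient of $\Pi$ through which $\epsilon$, $\Gamma_\Sigma$, the classes in $K(\Sigma)$, the modules, and all $\xi,\eta,\Omega$ factor. By Chebotarev's theorem there is $p\notin\Sigma$ whose Frobenius in this quotient is $g_\lambda h$. This place is split and satisfies (2). Since $g_\lambda h$ lies in the commutator subgroup of $\Pi$, it is trivial in $\Gamma_\Sigma$. So \eqref{eq:cf} gives $b$ as in (1).

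Both $\xi$ and $\eta$ vanish on $G_p$, and $\Omega|_{G_p}$ is the unramified character sending Frobenius to $\Omega(h)$. For $v\in\Sigma$ we choose $G_v$ so that it fixes the chosen cube root of $b$. This is possible because $G_K$ permutes the three cube roots transitively. The first assertion of (3) now follows from \ref{subs:family}.

Let $d_b$ be the differential for $P^b$. Then
\[d_b\tilde\xi(g,g')=d\tilde\xi(g,g')+\kappa_b(g)(\omega-1)g\xi(g').\]
As $d\Omega=\xi\cup\eta$, we may compute \eqref{eq:ct} for $P^b$ using $\tilde\xi$ and $e-\kappa_b\cup\Omega$.

At $v\in\Sigma$ the local terms for $P$ and $P^b$ coincide. At $v\notin\Sigma\cup\{p\}$ all cochains are unramified, and both terms vanish. At $p$ we take $\xi_p=0$. The two terms then differ by $\inv_p(\kappa_b\cup\Omega)=\pm\Omega(h)$.
\end{proof}

\section{The curves $X^3+Y^3=AZ^3$}\label{sect:curves}

\subsection{Lattices}\label{subs:lattices} Let $E_A$ be the elliptic curve $X^3+Y^3=AZ^3$. Its points with $Z=0$ form a subgroup isomorphic to $\mu$. Let $\phi:E_A\to E_A'$ be the quotient by this subgroup, and let $\Lambda_A$ be the $3$-adic Tate module of $E_A'$. It is free of rank one over $\O\otimes\Z_3$, and the Tate module of $E_A$ is $\pi\Lambda_A$. With a suitable normalization of the action of $\O$, a cube root of $A$ identifies $\Lambda_A$ with $\Lambda_1$, where $g$ now acts as $\omega^{\kappa_A(g)}g$.

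The module $\gr^i=\pi^i\Lambda_A/\pi^{i+1}\Lambda_A$ does not depend on $A$. It is isomorphic to $\mu$ for even $i$ and to $\F_3$ for odd $i$. In particular $G_K$ acts on $\Lambda_A$ through $\Pi$.

Each $\pi^i\Lambda_A/\pi^j\Lambda_A$ is the kernel of an isogeny, and we give it the images of the local Kummer maps as local conditions. A local cocycle satisfying this condition will be called a \emph{Kummer cocycle}. These conditions are compatible with submodules and quotients. By Tate's local duality, they are also compatible with the Weil pairings. The module $\Lambda_A/\pi^2$ is a twist family, and its twist by $b$ is $\Lambda_{Ab}/\pi^2$.

\subsection{Selmer groups}\label{subs:selmer} Let $L_v(A)$ and $L_v'(A)$ be the local conditions on $\gr^0$ and $\gr^1$. They are exact annihilators of each other. Let
\[S(A)\subset K^\times/3,\qquad S'(A)\subset H^1(K,\F_3)\]
be the corresponding Selmer groups. Let $R(A)\subset S(A)$ and $R'(A)\subset S'(A)$ be the images of $E_A'(K)$ and $E_A(K)$.

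A class $x$ lies in $L_v(A)$, respectively in $R(A)$, exactly when the curve
\begin{equation}\label{eq:torsor}
xX^3+x^{-1}Y^3=AZ^3
\end{equation}
has a point over $K_v$, respectively over $K$. Thus $A\in R(A)$. At a finite place $v\nmid3$, the group $L_v(A)$ consists of the classes of units if $3\mid v(A)$. Otherwise it is generated by $A$, as one sees by comparing valuations in \eqref{eq:torsor}.

The construction of \ref{subs:pairing}, applied to $\Lambda_A/\pi^2$, gives a bilinear form $\beta_A$ on $S(A)$ whose radical contains $R(A)$. Applied to $\pi\Lambda_A/\pi^3\Lambda_A$, it gives a form on $S'(A)$. Up to sign, these forms are induced by the classical pairings on $\Sha(E_A)$ and $\Sha(E_A')$. Hence both are alternating \cite{cassels}.

From now until the end of Section~\ref{sect:third}, we suppose that all places above $3$ are split.

\begin{lem}\label{lem:euler}
Let $r_1$ be the number of real places of $K$, and let $\iota(A)$ be the number of inert places $v$ with $3\nmid v(A)$. Then
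\[\dim S(A)-\dim S'(A)=\tfrac12r_1-1+\iota(A).\]
\end{lem}

\begin{proof}
By the Greenberg--Wiles formula \cite[Thm.~8.7.9]{nsw}, the left side equals
\[-1+\sum_v\bigl(\dim L_v(A)-\dim\mu(K_v)\bigr).\]
At a split place, multiplication by $\pi$ identifies $L_v(A)$ with its annihilator $L_v'(A)$. Therefore
\begin{equation}\label{eq:half}
\dim L_v(A)=\tfrac12\dim K_v^\times/3.
\end{equation}
So the places above $3$ contribute $\frac12[K:\Q]$ in total, and the other finite split places contribute $0$. A complex place contributes $-1$, and a real place contributes $0$. The inert places contribute $\iota(A)$.
\end{proof}

\begin{lem}\label{lem:rank}
Assume $(\Sha)$. If $\dim S(A)+\dim S'(A)$ is even, then
\[\dim R(A)+\dim R'(A)\geq2.\]
\end{lem}

\begin{proof}
Write $E=E_A$ and $E'=E_A'$, and let $\hat\phi$ be the dual isogeny. Since $E(K)[\phi]=0$ and $E'(K)[\hat\phi]$ has order $3$, we have $\dim R(A)+\dim R'(A)=\rk E(K)+1$. It suffices to show that this number is even, or equivalently that $\dim\Sha(E)[\phi]+\dim\Sha(E')[\hat\phi]$ is even.

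By $(\Sha)$, the Cassels--Tate pairings are non-degenerate on the $3$-primary parts. So $\dim\Sha(E)[3]$ is even. The image of $\Sha(E)[3]$ under $\phi$ is $\Sha(E')[\hat\phi]\cap\phi\Sha(E)$. This is the radical of the pairing restricted to $\Sha(E')[\hat\phi]$, and so has even codimension there.
\end{proof}

\begin{prop}\label{prop:second_twist}
Let $\Ac\subset K^\times$ be finite, with $\lambda(A)\neq0$ for all $A\in\Ac$, and put $U_A=S(A)\cap\ker\lambda$. Apply Prop.~\ref{prop:variation} with $\Ac\subset K(\Sigma)$, including the tests $(\Lambda_A/\pi^2,x,x')$ for all $A\in\Ac$ and $x,x'\in U_A$. Then
\[S(Ab)=\<Ab\>\oplus U_A,\qquad S'(Ab)=S'(A),\qquad\beta_{Ab}=\beta_A+\theta_h\ \text{ on }U_A.\]
Here $\theta_h$ is an alternating form on $\sum_AU_A$. Every alternating form on this space occurs for some $h$, and $\theta_h=0$ if $h\in[\Pi_0,[\Pi_0,\Pi_0]]$.
\end{prop}

\begin{proof}
The local conditions for $A$ and $Ab$ differ only at $p$, where $L_p(Ab)=\<Ab\>$. After division by a power of $Ab$, an element of $S(Ab)$ is thus a cube at $p$. This gives the first formula. The characters in $S'(A)$ are trivial at $p$, so they lie in $S'(Ab)$. Equality follows from Lemma~\ref{lem:euler}.

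For the test $(\Lambda_A/\pi^2,x,x')$, equation \eqref{eq:omega} shows that $\Omega$ is additive on $[\Pi_0,\Pi_0]$. It also gives
\[\Omega([g_1,g_2])=\pm\bigl(x(g_1)x'(g_2)-x(g_2)x'(g_1)\bigr),\]
with a fixed sign. The remaining assertions follow, because $g_1$ and $g_2$ can induce arbitrary linear forms on $K^\times/3$.
\end{proof}

\section{The Brauer--Manin condition}\label{sect:brauer}

\subsection{Admissible values}\label{subs:admissible} Let $\mathcal Z$ be as in \eqref{eq:Z}, and let $t:\mathcal Z\to\mathbb G_m$ be the common value of the $r$ forms. We suppose that $m_1,\dots,m_r$ are independent in $K^\times/3$, and denote their span by $M$. Let $\Sigma_0$ be a finite set of places outside which all the coefficients are units.

The curve $a_ix^3+a_i'y^3=B$ is an affine part of \eqref{eq:torsor} with $x=m_i$ and $A=c_iB$. Its points at infinity are not rational. Hence $\mathcal Z(K)\neq\emptyset$ as soon as $m_i\in R(c_iB)$ for some $B$ and all $i$.

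A \emph{local datum} is a family $(B_v)_{v\in\Sigma_0}$ with $B_v\in t(\mathcal Z(K_v))$. We call $B\in K^\times$ \emph{admissible} for it if:
\begin{enumerate}
\item $B\in B_vK_v^{\times3}$ for all $v\in\Sigma_0$;
\item all the $m_i$ are cubes at each $v\notin\Sigma_0$ with $3\nmid v(B)$.
\end{enumerate}
In that case $m_i\in S(c_iB)$ for all $i$, by \ref{subs:selmer}.

We call the datum \emph{unobstructed} if
\begin{equation}\label{eq:unobstructed}
\sum_i\beta_{c_iB}(m_i,w_i)=0
\end{equation}
for every admissible $B$ and every symmetric matrix $(n_{ij})$ over $\F_3$ such that each $w_i=\prod_jm_j^{n_{ij}}$ lies in $S(c_iB)$.

\begin{prop}\label{prop:brauer}
If $(z_v)\in\prod_v\mathcal Z(K_v)$ is orthogonal to $\Br_{\mathrm{nr}}\mathcal Z$, then the local datum $(t(z_v))_{v\in\Sigma_0}$ is unobstructed.
\end{prop}

\begin{proof}
The curve $E_1$ has a rational point of order $3$. So $E_1[3]$ splits, and hence so does its twist $\Lambda_1/\pi^2$ by $\epsilon$. We may therefore write a cocycle with values in $\Lambda_A/\pi^2$ as a pair $(x,f)$, where $x$ is a cocycle with values in $\mu$ and $f$ is an $\F_3$-valued cochain with $df=-\kappa_A\cup x$.

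We fix cube roots of all $m_i$ and $c_i$, and write $m_i$ also for $\kappa_{m_i}$. On the \'etale fundamental group of $\mathcal Z$ put $\kappa_i=\kappa_{c_i}+\kappa_t$. The tautological point $(x_i,y_i)$ gives a section of $E'_{c_it}$ over $\mathcal Z$. The Kummer class of this section is represented by a cocycle $(m_i,f_i)$, with $df_i=-\kappa_i\cup m_i$.

For $i<j$, choose a $2$-cochain $e_{ij}$ on $G_K$ with $de_{ij}=(\kappa_{c_i}-\kappa_{c_j})\cup m_i\cup m_j$. The pointwise product $m_i\cdot m_j$ has coboundary $-m_i\cup m_j-m_j\cup m_i$. It follows that
\begin{equation}\label{eq:alpha}
\alpha_{ij}=f_i\cup m_j+f_j\cup m_i+\kappa_j\cup(m_i\cdot m_j)+e_{ij}
\end{equation}
is a $2$-cocycle with values in $\mu$. It defines a class in $\Br\mathcal Z$.

We claim that $\alpha_{ij}$ is constant on $\mathcal Z(K_v)$ for $v\notin\Sigma_0$, and zero for almost all $v$. Choose an unramified cochain $e_v$ on $G_v$ with $de_v=de_{ij}$. For almost all $v$ we can take $e_v=e_{ij}$. It suffices to show that \eqref{eq:alpha}, with $e_v$ in place of $e_{ij}$, vanishes at every $z\in\mathcal Z(K_v)$. If $3\mid v(t(z))$, the elliptic curves have good reduction, so every cochain in \eqref{eq:alpha} is unramified. Otherwise $m_i$ and $m_j$ are cubes in $K_v$. Their cocycles then vanish over $K_v(\omega)$, and only the unramified term $e_v$ remains. This proves the claim.

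By Harari's theorem \cite[Thm.~2.1.1]{harari}, a class in $\Br\mathcal Z$ that is not unramified takes a non-zero value on $\mathcal Z(K_v)$ for infinitely many $v$. Hence $\alpha_{ij}\in\Br_{\mathrm{nr}}\mathcal Z$. In particular its values do not change when a point is scaled.

Now let $B$ be admissible. Choose points $z_v'\in\mathcal Z(K_v)$ with $t(z_v')=B$, obtained by scaling $z_v$ when $v\in\Sigma_0$. By the claim, $\sum_v\inv_v\alpha_{ij}(z_v')=0$.

Since $t$ is not geometrically a cube, we can choose the map from $G_v$ to the fundamental group at $z_v'$ so that $\kappa_t$ pulls back to $\kappa_B$. Then $(m_i,f_i)$ pulls back to a Kummer cocycle $(m_i,f_{i,v})$ for $\Lambda_{c_iB}/\pi^2$.

The obstruction to lifting $m_i$ to a global cocycle $(m_i,F_i)$ lies in $H^2(K,\F_3)$ and is locally trivial, so such a lift exists. Substituting $F_i$, $F_j$ and $\kappa_B$ into \eqref{eq:alpha} gives a class in $\Br K$. Subtracting it and using reciprocity, we obtain
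\[\sum_v\inv_v\bigl((F_i-f_{i,v})\cup m_j+(F_j-f_{j,v})\cup m_i\bigr)=0.\]
Multiply by $n_{ij}$ and sum over $i<j$. As $\beta_{c_iB}(m_i,m_i)=0$, the result is \eqref{eq:unobstructed}.
\end{proof}

\section{The second descent}\label{sect:second}

\begin{lem}\label{lem:linear}
Let $U_1,\dots,U_r$ be subspaces of odd dimension of a finite-dimensional $\F_3$-space $U$, with $r\geq2$. Let $m_i\in U_i$ be independent, and let $\beta_i$ be an alternating form on $U_i$. Suppose that:
\begin{enumerate}
\item $W_i=U_i\cap\sum_{j\neq i}U_j$ has codimension at least $2r+1$ in $U_i$, for each $i$;
\item $\sum_i\beta_i(m_i,w_i)=0$ whenever $(n_{ij})$ is symmetric and $w_i=\sum_jn_{ij}m_j$ lies in $U_i$ for all $i$.
\end{enumerate}
Then there is an alternating form $\theta$ on $U$ such that $\beta_i+\theta|_{U_i}$ has radical $\<m_i\>$ for every $i$.
\end{lem}

\begin{proof}
A relation $\sum_im_i\wedge w_i=0$ holds only if $w_i=\sum_jn_{ij}m_j$ with $(n_{ij})$ symmetric. By (2), the rule $m_i\wedge w\mapsto-\beta_i(m_i,w)$, for $w\in U_i$, therefore extends to a linear form on $\bigwedge^2U$. After adding this form, we may suppose that $m_i$ lies in the radical of $\beta_i$.

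Let $M$ be the span of the $m_i$, and let $W_i^0$ be a complement of $M\cap W_i$ in $W_i$. Add to every $\beta_i$ one uniformly random alternating form on $U/M$. The resulting form on $W_i^0$ is uniformly distributed. A given non-zero vector lies in its radical with probability $3^{1-\dim W_i^0}$, so the expected order of the radical is less than $4$. For some choice, all $r$ radicals have order less than $4r\leq3^r$. We may thus suppose also that $\beta_i|_{W_i}$ has a radical of dimension less than $2r$.

The image of $W_i$ in the even-dimensional space $U_i/\<m_i\>$ has codimension at least $2r$. This exceeds the dimension of its radical. So the form on this image extends to a non-degenerate alternating form $\beta_i'$ on $U_i/\<m_i\>$. The difference $\beta_i'-\beta_i$ restricts to zero on $W_i$. Hence it extends to a form $\theta_i$ on $U$ that restricts to zero on $\sum_{j\neq i}U_j$. Adding $\sum_i\theta_i$ finishes the proof.
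\end{proof}

\begin{prop}\label{prop:second}
Assume $(\Sha)$. Suppose that the finite places of $\Sigma_0$ are split, and let $(B_v)$ be an unobstructed local datum. Let $\Sigma\supset\Sigma_0$ be obtained by adding split places at which all the $m_i$ are cubes, and choose $B_v\in K_v^\times$ at the added places. Suppose that for each $i$ there are at least $2r+1$ places $v\in\Sigma$ with
\[L_v(c_iB_v)\not\subset\sum_{j\neq i}L_v(c_jB_v).\]
Then $\mathcal Z(K)\neq\emptyset$.
\end{prop}

\begin{proof}
Every element of $\Gamma_\Sigma$ is the Frobenius of infinitely many inert places. Choose a finite set $Q$ of inert places and $q\in Q$ such that:
\begin{enumerate}
\item the Frobenius elements of $Q\setminus\{q\}$ generate $\Gamma_\Sigma$;
\item $\frac12r_1-1+|Q|$ is even;
\item \eqref{eq:cf} holds with $n_v=1$ on $Q$ and $n_v=0$ elsewhere.
\end{enumerate}
The last condition is met by choosing $q$ last. The resulting $B$ is admissible. Put $A_i=c_iB$.

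At $v\in Q$ we have $L_v(A_i)=K_v^\times/3$ and $L_v'(A_i)=0$. By (1), $S'(A_i)=0$. By (2) and Lemma~\ref{lem:euler}, $\dim S(A_i)$ is even.

Let $\lambda$ be the valuation at $q$ modulo $3$, and put $U_i=S(A_i)\cap\ker\lambda$. This space has odd dimension and contains $m_i$. By (1) and \eqref{eq:cf}, it surjects onto $\bigoplus_{v\in\Sigma}L_v(A_i)$. Hence hypothesis (1) of Lemma~\ref{lem:linear} holds. Hypothesis (2) is \eqref{eq:unobstructed}.

Apply Prop.~\ref{prop:second_twist}, with $\theta_h$ the form given by that lemma. Then $S'(A_ib)=0$, the dimension of $S(A_ib)$ is even, and $\beta_{A_ib}$ has radical $\<A_ib,m_i\>$. The group $R(A_ib)$ lies in this radical, and has dimension at least $2$ by Lemma~\ref{lem:rank}. So it contains $m_i$.
\end{proof}

\subsection{Extension of the ground field}\label{subs:base_change} By weak approximation there is a quadratic extension $K'/K$, different from $k$, with $K'\otimes K_v\simeq k\otimes K_v$ for all $v\in\Sigma_0$. Then $\omega\notin K'$, the field $K'$ is totally complex, and all its places above $\Sigma_0$ are split.

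A family of local points orthogonal to $\Br_{\mathrm{nr}}\mathcal Z$ remains orthogonal to the unramified Brauer group over any finite extension of $K$. This follows by taking corestrictions.

\begin{proof}[Proof of Theorem~\ref{thm:systems}]
For (1), Prop.~\ref{prop:brauer} gives an unobstructed datum. Fix $i$. By the independence hypothesis and Chebotarev's theorem, there are infinitely many split places at which all $m_j$ are cubes, the $c_j$ with $j\neq i$ lie in one cube class, and $c_i$ lies in another. We add $2r+1$ such places for each $i$, and take $B_v$ to be a uniformizer there. Since $L_v(c_jB_v)=\<c_jB_v\>$, Prop.~\ref{prop:second} applies.

For (2), apply (1) over the field $K'$ of \ref{subs:base_change}. By adjoining cube roots one also finds a point of $\mathcal Z$ whose degree is a power of $3$. Together these points give a zero-cycle of degree one.
\end{proof}

\section{The third descent}\label{sect:third}

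In this section $r=2$, so that $M=\<m_1,m_2\>$ has dimension $2$. We write $N_A=\Lambda_A/\pi^3$.

\subsection{Tight elements}\label{subs:tight} Fix a non-zero $y\in H^1(K,\F_3)$. We call $A\in K^\times$ \emph{tight} if $A\notin M$ and
\[S(A)=\<A\>\oplus M,\qquad S'(A)=\<y\>,\qquad\beta_A=0.\]
The alternating form on $S'(A)$ is then zero. By \ref{subs:pairing}, the class $y$ lifts to $\Sel(\pi N_A)$. Viewed in $\Sel((\gr^2)^\vee)$, it also lifts to a class $y_A\in\Sel((\pi N_A)^\vee)$.

For $x\in M$ put
\[\gamma_A(x)=\<x,y_A\>_{N_A},\]
using the sequence $0\to\pi N_A\to N_A\to\gr^0\to0$.

Since $\beta_A=0$, the class $x$ lifts to $\Sel(N_A/\pi^2)$. This lift extends to a global cocycle $\psi$ with values in $N_A$, because the obstruction in $H^2(K,\mu)$ is locally trivial. For each $v$ there is a Kummer cocycle $\psi_v$ with $\psi_v\equiv\psi\bmod\pi^2$. For any such $\psi$ and $\psi_v$,
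\begin{equation}\label{eq:gamma}
\gamma_A(x)=\sum_v\inv_v\bigl((\psi-\psi_v)\cup y\bigr).
\end{equation}
In particular, the linear form $\gamma_A:M\to\F_3$ does not depend on $y_A$.

\begin{lem}\label{lem:criterion}
Assume $(\Sha)$. If $A$ is tight and $\gamma_A\neq0$, then $\ker\gamma_A\subset R(A)$.
\end{lem}

\begin{proof}
The Weil pairing identifies $N_A^\vee$ with $\pi\Lambda_A/\pi^4\Lambda_A$. If $y$ came from a point of $E_A(K)$, we could take $y_A$ in the image of $\Sel(N_A^\vee)$, and $\gamma_A$ would vanish. Thus $R'(A)=0$, and Lemma~\ref{lem:rank} gives $R(A)\cap M\neq0$. This intersection is contained in the line $\ker\gamma_A$.
\end{proof}

\subsection{Comparison of two curves}\label{subs:comparison} We call a pair $(A,A')$ of tight elements \emph{neighbouring} if $L_v(A)=L_v(A')$ at all places with at most one exception, and if $L_v(A)=\<A\>$ at the exceptional place.

For such a pair, let
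\[F=N_A\times_{\gr^0}N_{A'},\qquad P=F/\pi^2F.\]
We give $F$ its conditions as a submodule of $N_A\oplus N_{A'}$. Then $P$ is a twist family, whose twist by $b$ is the module attached to $(Ab,A'b)$.

The groups underlying $N_A$ and $N_{A'}$ are the same. The submodule $\pi F$ consists of the pairs $(n,n')$ with $n,n'\in\pi N_A$ and $n\equiv n'\bmod\pi^2$. The submodule $\pi^2F$ is the diagonal copy of $\gr^2$. There are exact sequences
\begin{equation}\label{eq:layers}
0\to\gr^1\to P/\pi P\to\gr^0\to0,\qquad0\to\gr^2\to\pi P\to\gr^1\to0,
\end{equation}
in which the submodules are identified through $(n,n')\mapsto n-n'$.

Put $u=A/A'$. On both extensions, an element $g\in\Pi_0$ acts so that $g-1$ is the map $u(g)(\omega-1)$ from the quotient to the submodule.

\begin{lem}\label{lem:comparison}
Let $(A,A')$ be neighbouring, and let $x\in M$. There are classes $\xi\in\Sel(P/\pi P)$ lifting $x$ and $\eta\in\Sel((\pi P)^\vee)$ lifting $y$. For any such classes,
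\[\<\xi,\eta\>_P=\gamma_A(x)-\gamma_{A'}(x).\]
If $\lambda(x)=0$ and $\lambda(A)\neq0$, they can be chosen so that $(P,\xi,\eta)$ is a test.
\end{lem}

\begin{proof}
We use the following observation. A local cocycle satisfying the condition on a subquotient of $F$ is exactly the image of a pair of Kummer cocycles. This holds for classes by definition, and one adjusts the pair by a coboundary.

The pair $(y_A,-y_{A'})$ defines a cocycle with values in $(\pi F)^\vee$ that kills $\pi^2F$. It is orthogonal to pairs of Kummer cocycles. So it gives a class $\eta$ as required.

Choose $\psi$ for $A$ and $\psi'$ for $A'$ as in \ref{subs:tight}, lifting the same cocycle $\kappa_x$. The image $\xi_0$ of $(\psi,\psi')$ in $P/\pi P$ agrees locally with the image of $(\psi_v,\psi_v')$. So $\xi_0$ is a Selmer class. The difference $(\psi-\psi_v,\psi'-\psi_v')$ maps into $\gr^2\subset\pi P$, and every lift $\eta$ restricts to $y$ there. Thus \eqref{eq:ct} and \eqref{eq:gamma} give the formula for $\xi_0$ and every $\eta$.

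Any other $\xi$ differs from $\xi_0$ by the image of some $z\in H^1(K,\gr^1)$. By the observation, $z$ lies in $L_v'(A)+L_v'(A')$ for every $v$. It therefore lies in $L_v'(A)$ away from the exceptional place. By reciprocity it is orthogonal to $A$ at that place too, so $z\in S'(A)$. Adding to $\psi$ a lift of $z$ to $\Sel(\pi N_A)$ replaces $\xi_0$ by $\xi$. This proves the formula in general.

Finally, suppose that $\lambda(x)=0$ and $\lambda(A)\neq0$. Since $H^1(H,\gr^1)=0$ and $x$ restricts to zero on $H$, so does $\xi$. The restriction of $\eta$ to $H$ comes from $H^1(H,(\gr^1)^\vee)=H^1(H,\mu)$, which is generated by $A$. By the observation, the local condition on $\pi P$ maps into $L_v'(A)$. So the image of $A\in H^1(K,(\gr^1)^\vee)$ lies in $\Sel((\pi P)^\vee)$. We subtract a suitable multiple of it from $\eta$.
\end{proof}

\begin{prop}\label{prop:third_twist}
Suppose that $\lambda(M)=0$. Let $\Ac$ be a finite set of tight elements with $\lambda(A)\neq0$, and let $\Sigma$ be a finite set of places. Let $J\subset\ker\lambda$ be a finite subgroup, and let $\theta:J\times M\to\F_3$ be any bilinear map.

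Then there are $b$ and $p$ satisfying \textup{(1)} and \textup{(2)} of Prop.~\ref{prop:variation} such that $Ab$ is tight for every $A\in\Ac$, and
\[\gamma_{Ab}-\gamma_{A'b}=\gamma_A-\gamma_{A'}+\theta(A/A',\cdot)\]
for every neighbouring pair $(A,A')$ in $\Ac$ with $A/A'\in J$.
\end{prop}

\begin{proof}
Enlarge $\Sigma$ so that $\Ac\subset K(\Sigma)$. We use the tests of Prop.~\ref{prop:second_twist}, together with one test from Lemma~\ref{lem:comparison} for each pair and each $x\in M$.

Consider a test of the second kind, and put $u=A/A'$. Take $g_1,g_2,g_3\in\Pi_0$ with $y(g_1)=y(g_2)=0$ and $y(g_3)=1$. Put
\[s=[g_2,g_3],\qquad h=[g_1,s].\]
By \eqref{eq:layers}, the element $s$ acts trivially on $P/\pi P$ and on $(\pi P)^\vee$. Moreover $\xi(s)\in\gr^1$ and $\eta(s)\in(\gr^1)^\vee$ are fixed by $\Pi_0$. Hence $\xi(h)=0$ and $\eta(h)=0$.

The cocycle relation gives
\[\eta(s)=(g_2-1)\eta(g_3)-(g_3-1)\eta(g_2)=\pm u(g_2).\]
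Applying \eqref{eq:omega} to $g_1s=hsg_1$, we find
\[\Omega(h)=\{\xi(s),\eta(g_1)\}-\{\xi(g_1),\eta(s)\}=\pm\,x(g_1)u(g_2).\]
The first term vanishes because $y(g_1)=0$. The signs depend only on the fixed identifications of the $\gr^i$.

The linear forms induced by $g_1$ and $g_2$ on $K^\times/3$ are arbitrary. So, for a suitable product $h$ of such elements, Prop.~\ref{prop:variation} gives
\[\<\xi,\eta\>_{P^b}=\<\xi,\eta\>_P+\theta(u,x)\]
for all these tests. Since $h\in[\Pi_0,[\Pi_0,\Pi_0]]$, Prop.~\ref{prop:second_twist} shows that every $Ab$ is tight.

The element $u$ is a cube at $p$, and $b$ is a cube on $\Sigma$. So $(Ab,A'b)$ is again neighbouring. We conclude by applying Lemma~\ref{lem:comparison} to both pairs.
\end{proof}

\begin{prop}\label{prop:third}
Assume $(\Sha)$. Suppose that $K$ is totally complex, that all places of $\Sigma_0$ are split, and that $\rho=c_1/c_2$ is a non-trivial element of $M$. Let $(B_v)$ be an unobstructed local datum with $L_v(c_1B_v)=L_v(c_2B_v)$ for all $v\in\Sigma_0$. Then $\mathcal Z(K)\neq\emptyset$.
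\end{prop}

\begin{proof}
For admissible $B$, the conditions $L_v(c_1B)$ and $L_v(c_2B)$ agree at every place. Indeed, $\rho$ is a cube at each $v\notin\Sigma_0$ with $3\nmid v(B)$. So the two curves have the same groups $S$ and $S'$, and $M\subset S$.

We modify $B$ several times. Each time, $\Sigma$ contains $\Sigma_0$ and the supports of all elements chosen so far. The new factor is a cube on $\Sigma$, and $m_1,m_2$ are cubes at the new places. So $B$ remains admissible.

\emph{Step 1: the Selmer groups.} By \eqref{eq:cf}, there is an admissible $B$ whose valuation outside $\Sigma_0$ is prime to $3$ at exactly three places, all inert. Let $\lambda$ be the valuation modulo $3$ at one of them. By Lemma~\ref{lem:euler}, $\dim S-\dim S'=2$. Since $S\supset\<c_1B\>\oplus M$, there is a non-zero $y\in S'$.

Suppose that $\dim S>3$. Choose split places $p_1,p_2\notin\Sigma$ with opposite Frobenius elements in $\Gamma_\Sigma$ and with $y(\Frob_{p_1})\neq0$. We also require the localizations at $p_1$ and $p_2$ to be independent linear forms on $S$ that vanish on $M$. By \eqref{eq:cf}, there is $b$ that is a cube on $\Sigma$ and has valuation $1$ at $p_1,p_2$ and $0$ elsewhere, modulo $3$.

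Reciprocity with $y$ shows that any element of $S(c_1Bb)$ has equal valuations modulo $3$ at $p_1$ and $p_2$. After division by a power of $c_1Bb$, it is a cube at both places and lies in $S(c_1B)$. Hence replacing $B$ by $Bb$ lowers $\dim S$ by one. Repeating this, we reach
\[S=\<c_1B\>\oplus M,\qquad S'=\<y\>\]
for some $y$, which we now fix.

\emph{Step 2: tightness.} By Prop.~\ref{prop:second_twist} we can arrange that $\beta_{c_1B}(m_1,m_2)=0$. Then \eqref{eq:unobstructed} gives $\beta_{c_2B}(m_2,m_1)=0$. So $c_1B$ and $c_2B$ are tight, and they form a neighbouring pair.

\emph{Step 3: the difference of the two forms.} Let $\delta:M\to\F_3$ be the linear form with $\delta(m_1)=\delta(m_2)=1$. By Prop.~\ref{prop:third_twist} with $J=\<\rho\>$, we can arrange that
\[\gamma_{c_1B}-\gamma_{c_2B}=\delta.\]

\emph{Step 4: a grid of twists.} Apply Prop.~\ref{prop:third_twist} nine times to this same pair, with $\theta=0$ and with increasing sets $\Sigma$. This gives $b_1,\dots,b_9$ with distinct places $p_1,\dots,p_9$. The classes $\rho,b_1,\dots,b_9$ are independent and lie in $\ker\lambda$. Let $J$ be their span.

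The pairs $(c_1Bb_i,c_2Bb_i)$ are neighbouring. So are the pairs $(c_1B,c_1Bb_i)$: their conditions differ only at $p_i$, where $c_1B$ is a unit class and not a cube.

Apply Prop.~\ref{prop:third_twist} once more, to all these pairs. We take $\theta(\rho,\cdot)=0$. We choose the forms $\theta(b_i,\cdot)$ so that the nine differences
\[\gamma_{c_1Bb}-\gamma_{c_1Bb_ib},\qquad1\leq i\leq9,\]
are the nine elements of $\Hom(M,\F_3)$. Whatever $\gamma_{c_1Bb}$ is, one of the elements $B^*=Bb_ib$ then satisfies
\[\gamma_{c_1B^*}(m_1)=0,\qquad\gamma_{c_1B^*}(m_2)=1.\]
We still have $\gamma_{c_1B^*}-\gamma_{c_2B^*}=\delta$. Hence
\[\gamma_{c_2B^*}(m_1)=-1,\qquad\gamma_{c_2B^*}(m_2)=0.\]
Lemma~\ref{lem:criterion} gives $m_1\in R(c_1B^*)$ and $m_2\in R(c_2B^*)$.
\end{proof}

\section{Diagonal cubic surfaces}\label{sect:proof}

\subsection{Selmer's case}\label{subs:selmer_case} We recall why a surface $x^3+my^3=c(z^3+mw^3)$ satisfies the Hasse principle. We may suppose that $m$ is not a cube. Put $F=K(\vartheta)$, where $\vartheta^3=m$.

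Local solubility makes $c$ a norm from $F$ everywhere locally. By Hasse's theorem, $c$ is a norm for the cyclic extension $F(\omega)/k$. So $c^2$, and hence $c$, is a norm for $F/K$. Let $f\in F$ have norm $c$. The planes $f\cdot(K+K\vartheta)$ and $K+K\vartheta$ meet non-trivially in $F$. Taking the norm of a non-zero common element gives a rational point.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $V$ as $a_1x_1^3+a_1'y_1^3=a_2x_2^3+a_2'y_2^3$. Then $\mathcal Z$ is a $\mathbb G_m$-torsor over a dense open subset of $V$, and $\Br_{\mathrm{nr}}\mathcal Z=\Br V$. Since $\Br V/\Br K$ is finite, we can move a point of $V(\mathbb A_K)^{\Br}$ into this open subset. We lift it to a family $(z_v)$ of points of $\mathcal Z$.

If $m_1$ or $m_2$ is a cube, then $V$ has an obvious point. If one of $m_1m_2$, $m_1/m_2$ and $\rho=c_1/c_2$ is a cube, then \ref{subs:selmer_case} applies after a permutation of the variables. So we may suppose that $\dim M=2$ and that $\rho$ is not a cube.

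A cubic surface with a point over a quadratic extension has a rational point, as one sees from the line through two conjugate points. We may therefore replace $K$ by any tower of quadratic extensions not containing $\omega$. This does not change the relations among the coefficients modulo cubes. By \ref{subs:base_change}, we may suppose that $K$ is totally complex and that all places of $\Sigma_0$ are split. The datum $B_v=t(z_v)$ is unobstructed by Prop.~\ref{prop:brauer}. There are three cases.

If $\rho\notin M$, then Theorem~\ref{thm:systems}.(1) applies.

Suppose that $L_v(c_1B_v)\neq L_v(c_2B_v)$ for some $v\in\Sigma_0$. By \eqref{eq:half}, neither group contains the other. Pass to a multiquadratic extension of degree $8$, not containing $\omega$, in which $v$ splits completely. The induced datum is again unobstructed, by \ref{subs:base_change} and Prop.~\ref{prop:brauer}. There are now $8\geq2r+1$ places of this kind, so Prop.~\ref{prop:second} applies.

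In the remaining case, the hypotheses of Prop.~\ref{prop:third} hold.
\end{proof}

\subsection{Examples} Let $p$ and $q$ be distinct primes congruent to $8$ modulo $9$, and consider
\[x^3+p^2y^3=pqz^3+q^2w^3.\]
Modulo cubes we have $M=\<p,q\>$ and $\rho=p$. The class $\rho$ is a cube at $3$ and at $q$. At a place above $p$, both local conditions must be $\<p\>$. So this surface falls under the last case of the proof, for every choice of local points.

Next let $p_1,q_1,\dots,p_r,q_r$ be distinct primes congruent to $8$ modulo $9$. Let $K\neq\Q(\omega)$ be a quadratic field that has the same completions as $\Q(\omega)$ at $3$ and at these primes. For the system
\[p_1x_1^3+q_1y_1^3=\dots=p_rx_r^3+q_ry_r^3\neq0\]
the values $B_v=1$ form a local datum. If $B$ is admissible and $j\neq i$, then every class in $S(c_iB)$ has valuation divisible by $3$ at $p_j$. So the matrix $(n_{ij})$ in \eqref{eq:unobstructed} is diagonal, and the datum is unobstructed. Under $(\Sha)$, the proof of Theorem~\ref{thm:systems} shows that the system has a solution in $K$, for every $r$.

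\end{document}

Correction: the bibliography above is cut off at its fourth entry. Replace the whole environment with the following.

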